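\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\med}{med}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{\textsf{Fluctuations of the minimum bipartite matching
functional in Euclidean space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_N$ be the least total Euclidean length of a bipartite matching between two
independent uniform samples of size $N$ in $[0,1]^d$, $d\ge3$. We prove that the
variance of $L_N$ has exact order $N^{2/3}$ for $d=3$ and $N^{1/2}\log N$ for $d=4$,
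that it is asymptotic to $\sigma^2(d)N^{1-2/d}$ for $d\ge5$, and that $L_N$ obeys a
central limit theorem if and only if $d\ge4$. We also show that the edge lengths of
the optimal matching have stretched exponential tails on the scale $N^{-1/d}$.
\end{abstract}

\section{Introduction and statement of the results.}

\noindent Let $X_1,X_2,\ldots$ and $Y_1,Y_2,\ldots$ be independent uniform points of
$Q=[0,1]^d$. The minimum bipartite matching functional is
$$L_N=\min_\pi\sum_{i=1}^N|X_i-Y_{\pi(i)}|,$$
where $\pi$ runs over the permutations of $\{1,\ldots,N\}$. Thus $L_N/N$ is the
$1$-Wasserstein distance between the two empirical measures. Boutet de Monvel and
Martin \cite{BM} proved that for $d\ge3$ the ratio $L_N/N^{1-1/d}$ tends, in mean and
almost surely, to a constant $\beta(d)>0$; see also the earlier paper \cite{DY}.

This law of large numbers has been extended in several directions. Barthe and
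Bordenave \cite{BB} treated the costs $|x-y|^p$ with $p<d/2$, and Goldman and Trevisan
\cite{GT} obtained convergence of the mean for all $p\ge1$. Huesmann and Wachtel
\cite{HW} showed that different boundary conditions lead to the same constant. On the
two-dimensional torus the constant was determined in \cite{AGGT}.

Much less is known about the fluctuations of $L_N$. Azuma's inequality, used in
\cite{BM}, gives $\Var L_N=O(N)$. The Poincar\'e inequality, used in \cite{DMT}, gives
the same order, and we know of no better bound. Sharp results have been obtained
recently for a related functional, the \emph{quadratic} cost of transporting one sample
to the \emph{uniform measure} on the \emph{torus}. Following work of Ledoux \cite{Le}
on smoothed samples, Feng and Mordant \cite{FM} found its limit law, which is
non-Gaussian for $d=2,3$ and Gaussian for $d=4$. Feng \cite{Fe} found the order of its
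variance and a central limit theorem for $d\ge5$. These proofs rest on the
linearization of the Monge--Amp\`ere equation and on the cells of semi-discrete
transport, neither of which is available for $L_N$.

Here we determine the size of the fluctuations of $L_N$ in the whole range $d\ge3$, and
we decide when they are Gaussian. Put
$$V_N=N^{2/3}\quad(d=3),\qquad V_N=N^{1/2}\log N\quad(d=4),\qquad
V_N=N^{1-2/d}\quad(d\ge5).$$

\begin{theorem}\label{th1}
Let $d\ge3$ and $Z_N=(L_N-EL_N)/\sqrt{\Var L_N}$.
\begin{itemize}
\item[(a)] There are $c,C>0$, depending only on $d$, such that
$cV_N\le\Var L_N\le CV_N$ for large $N$.
\item[(b)] If $d\ge4$, then $Z_N$ converges in law to a standard Gaussian variable.
\item[(c)] If $d\ge5$, then $\Var L_N/N^{1-2/d}$ converges to a constant
$\sigma^2(d)>0$.
\item[(d)] If $d=3$, every subsequential limit $Z$ of $Z_N$ has $Ee^{\theta Z}=\infty$
for some $\theta>0$. In particular no such limit is Gaussian.
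\end{itemize}
\end{theorem}

The lower bound in (a) requires control of long edges. The argument that provides it
also gives a rate in the theorem of \cite{BM}.

\begin{theorem}\label{th2}
Let $d\ge3$ and let $\pi$ be the optimal permutation. There are $c,C>0$, depending only
on $d$, such that for all $N\ge1$ and $t>0$
$$P\big(|X_1-Y_{\pi(1)}|>tN^{-1/d}\big)\le Ce^{-ct^{1/4}},\qquad
P\big(|L_N/N^{1-1/d}-\beta(d)|>N^{-c}\big)\le Ce^{-N^c}.$$
\end{theorem}

The first bound gives $E\sum_i|X_i-Y_{\pi(i)}|^q=O(N^{1-q/d})$ for every $q>0$. This is
the case $p=1$ of the transfer conjecture of \cite{DMT}. Goldman, Koch and Trevisan
\cite{GKT} have obtained bounds of this kind for power costs, on the torus and up to
logarithmic factors, through a $p$-Laplace approximation.

\section{Proof of Theorem \ref{th1}.}

Throughout, $N$ is large and $\ell=N^{-1/d}$. The positive constants $c,C$ depend only
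on $d$ and on the parameters shown as subscripts. Note that $L_N$ is $1$-Lipschitz in
each point, that $EL_N\le CN\ell$ by \cite{BM}, and that
$$V_N\asymp\ell^{-2}\sum_{n\le N}n^{-4/d},\qquad V_N\ge N\ell^2 .$$
The proof combines two facts. The mean of $L_N$ is \emph{convex} in the law of the
$X_i$, whereas the length of a given matching is \emph{semiconcave} in their positions,
since
\begin{equation}\label{semi}
|z+h|\le|z|+\frac{h\cdot z}{|z|}+\frac{|h|^2}{2|z|}\qquad(z\ne0).
\end{equation}
Together they bound the interaction between two sample points by the Green operator of
the Laplacian. Hoeffding projections and martingales, which are also the tools of
\cite{FM,Fe}, then give the theorem.

The convexity holds for any assignment problem. For rows $r_1,\ldots,r_N\in\R^N$ let
$A=\min_\pi\sum_ir_i(\pi(i))$.

\begin{lemma}\label{convex}
Let $r_1,\ldots,r_m$ be independent with a common law $\mu$ of bounded support, and let
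the other rows be fixed. Then $\Psi(\mu)=E_\mu A$ is convex in $\mu$. In particular
\begin{equation}\label{tangent}
\Psi(\mu')\ge\Psi(\mu)+m\int E_\mu A(r,r_2,\ldots,r_N)\,(\mu'-\mu)(dr).
\end{equation}
\end{lemma}

\noindent The four-point inequality below is the exchange property of valuated matroids
\cite{DW}, whose link with tree metrics is known \cite{HM}. A similar concavity
property of matroid rank sums is used in \cite{DRY}.

\begin{proof}
Fix $r_3,\ldots,r_N$ and write $A(r_1,r_2)$. For any four rows $a,b,a',b'$,
$$A(a,b)+A(a',b')\ge\min\{A(a',b)+A(a,b'),\,A(b',b)+A(a,a')\}.$$
Indeed, superpose optimal assignments for the two terms on the left. The alternating
path starting at $a$ enters rows through edges of the second assignment, so it ends at
$a'$ or $b'$. Exchanging the two assignments along it gives the inequality.

Fix a row $o$ and let $H(r,r')=A(r,r')-A(r,o)-A(o,r')+A(o,o)$. The inequality, applied
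to $(r,r')$ and $(r'',o)$, reads $H(r,r')\ge\min\{H(r,r''),H(r'',r')\}$. Taking $r''=o$
gives $H\ge0$. For each $t>0$ the relation $H>t$ is symmetric and transitive, so its
indicator is a positive semidefinite kernel. Hence so is
$H=\int_0^\infty1_{\{H>t\}}dt$, and $\iint A\,d\nu\,d\nu\ge0$ for $\nu=\mu'-\mu$. The
second derivative of $\Psi(\mu+t\nu)$ is $m(m-1)$ times an average of such integrals.
\end{proof}

We now condition on some of the $2N$ points, which we call \emph{frozen}. There remain
$m$ \emph{free} points $X_i$ and $m'$ free points $Y_j$. Let $L^2_0$ be the space of
mean zero functions in $L^2(Q)$. The \emph{first-order kernel} $\varphi(x)$ of a free
point is the expectation of $L_N$ given the frozen points and given that this point is
at $x$, centered so as to lie in $L_0^2$. It is $1$-Lipschitz. The \emph{second-order
kernel} $K(x,x')$ of two free points is defined likewise and centered in each variable.
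We view it as an operator on $L^2_0$, and write $K^{XX}$, $K^{XY}$ or $K^{YY}$ according
to the types of the two points.

Let $e_k$, $k\in\mathbf N^d\setminus\{0\}$, be the orthonormal cosine basis of $L_0^2$,
so that $-\Delta e_k=\pi^2|k|^2e_k$. Define a linear map $T$ by
$Te_k=\nabla e_k/(\pi^2|k|^2)$. The field $Tf$ is tangent to the faces of $Q$, and
$-\dv Tf=f$, $\|\nabla Tf\|_2=\|f\|_2$. Let $W_Y(x)$ be the expectation of
$1/\dist(x,\{Y_1,\ldots,Y_N\})$ given the frozen points, and define an operator $G_Y$ by
$$\langle f,G_Yf\rangle=\int_Q(W_Y+\ell^{-1})|Tf|^2+\ell\|f\|_2^2 .$$
Define $W_X$ and $G_X$ symmetrically. Finally, let $s_n(B)$ be the distance in operator
norm from $B$ to the operators of rank less than $n$.

\begin{lemma}\label{green}
For all positions of the frozen points, and whenever the kernels are defined,
\begin{gather}
0\le(m-1)K^{XX}\le CG_Y,\qquad
mm'\langle f,K^{XY}g\rangle^2\le C\langle f,G_Yf\rangle\langle g,G_Xg\rangle,
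\label{KG}\\
s_n(G_Y)\le C(\ell^{-1}n^{-2/d}+\ell).\label{sG}
\end{gather}
The same holds with $X$ and $Y$ exchanged.
\end{lemma}

\begin{proof}
Positivity of $K^{XX}$ and $K^{YY}$ was shown in the proof of Lemma \ref{convex}. Let
$f,g$ be finite cosine sums, $v=Tf$ and $w=Tg$. Move each free $X_i$ by $tv(X_i)$ and
each free $Y_j$ by $tw(Y_j)$, and let $\Psi(t)$ be the conditional mean of the new
minimum length. Keeping the matching that is optimal at $t=0$, we get from (\ref{semi})
$$\Psi(t)+\Psi(-t)-2\Psi(0)\le2t^2\Big(m\int W_Y|v|^2+m'\int W_X|w|^2\Big).$$
For small $t$ the map $x\mapsto x+tv(x)$ is a diffeomorphism of $Q$, and the moved $X_i$
have density $1+tf+t^2f_2+O(t^3)$. Here
$2\int\varphi f_2=-\int\nabla\varphi\cdot\dv(v\otimes v)$ for smooth $\varphi$, by
Taylor's formula and an integration by parts, and hence for Lipschitz $\varphi$. The
same applies to the $Y_j$. Expanding the product of the densities to second order, we
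find
\begin{multline*}
m(m-1)\langle f,K^{XX}f\rangle+2mm'\langle f,K^{XY}g\rangle
+m'(m'-1)\langle g,K^{YY}g\rangle\\
\le\Psi''(0)+Cm\int|v||\nabla v|+Cm'\int|w||\nabla w|
\le Cm\langle f,G_Yf\rangle+Cm'\langle g,G_Xg\rangle .
\end{multline*}
Taking $g=0$ gives the first bound in (\ref{KG}). Dropping the two nonnegative terms on
the left and optimizing over multiples of $g$ gives the second.

For (\ref{sG}) we use the partition argument of Birman and Solomyak \cite{BS}. Let
$W=W_Y+\ell^{-1}$ and $q=d-1$, so that $d/2<q<d$. The $t$-neighbourhood of any $N$
points has volume at most $CNt^d$, whence $\|W\|_q\le C/\ell$. The H\"older and Sobolev
inequalities give $\|G_Y\|\le C/\ell$. They also give, for $v$ of mean zero on a cube
$B$ of side $h$,
$$\int_BW|v|^2\le Ch^{2-d/q}\|W\|_{L^q(B)}\int_B|\nabla v|^2 .$$
Starting from $Q$, split a dyadic cube whenever
$h^{2-d/q}\|W\|_{L^q(B)}>\|W\|_qn^{-2/d}$. At most $\min(h^{-d},h^{2q-d}n^{2q/d})$ cubes
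of side $h$ are split, so the final partition has at most $Cn$ cubes. If $Tf$ has mean
zero on each of them, then $\int W|Tf|^2\le C\ell^{-1}n^{-2/d}\|f\|_2^2$. These are at
most $Cn$ linear conditions on $f$, and (\ref{sG}) follows by the min-max principle.
\end{proof}

Suppose that $m,m'\ge\eps N$. By (\ref{KG}), each second-order kernel has the form
$G^{1/2}BG'^{1/2}$ with $G,G'\in\{G_X,G_Y\}$ and $\|B\|\le C_\eps/N$. Hence
$s_{2n-1}(K)\le C_\eps N^{-1}(\ell^{-1}n^{-2/d}+\ell)$. For an orthogonal projection
$\Pi$ of rank $\nu$, the operator and Hilbert--Schmidt norms therefore satisfy
\begin{equation}\label{norms}
\|K\|\le\frac{C_\eps}{N\ell},\qquad
\|\Pi K\|_{HS}^2\le\frac{C_\eps}{N^2}\sum_{n\le\nu}(\ell^{-2}n^{-4/d}+\ell^2).
\end{equation}

\medskip\noindent\emph{The upper bound on the variance.}
Fix $M\ge1$ and divide $Q$ into $\nu=\lceil M/\ell\rceil^d\le C_MN$ equal cubic cells.
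Let $\Pi$ be averaging over cells, and let $F$ be the expectation of $L_N$ given the
cell of each point. The Efron--Stein inequality, applied conditionally on the cells,
gives
\begin{equation}\label{cells}
E(L_N-F)^2\le CN\ell^2/M^2\le CV_N/M^2 .
\end{equation}
The second-order kernels $\tilde K$ of $F$ are the averages of $\Pi K\Pi$ over the
positions of the frozen points in their cells.

Freeze all the $Y_j$ and $X_1,\ldots,X_n$, and let $\varphi_n$, $\tilde K_n$ be the
kernels of $F$ for free points of type $X$. By exchangeability,
$$F-E[F|Y]=\sum_{n=0}^{N-1}\varphi_n(X_{n+1}),\qquad
\varphi_{n+1}-\varphi_n=\tilde K_n(\cdot,X_{n+1}),\qquad E[\tilde K_n|Y]=\tilde K_0 ,$$
and the first two formulas are martingale decompositions. By Lemma \ref{green},
$0\le(N-n-1)\tilde K_n\le C\tilde G$, where $\tilde G$ is an average of operators
$\Pi G_Y\Pi$. It depends on $Y$ only, and $\tr\tilde G^2\le C_MV_N$. Using this bound
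twice,
$$E\tr\tilde K_n^2\le\frac{CE\tr(\tilde G\tilde K_n)}{N-n-1}
=\frac{CE\tr(\tilde G\tilde K_0)}{N-n-1}\le\frac{C_MV_N}{N(N-n-1)}\qquad(n\le N-2).$$
Summing these increments, we obtain
\begin{equation}\label{log}
E\|\varphi_n-\varphi_0\|_2^2\le\frac{C_MV_N}N\log\frac{eN}{N-n}\qquad(n\le N-1).
\end{equation}
In the Hoeffding decomposition of $F$, the terms involving at least two of the $X_i$ add
up to $\sum_n(\varphi_n-\varphi_0)(X_{n+1})$. By (\ref{log}) their variance is at most
$C_MV_N$. The same is true of the terms involving at least two of the $Y_j$.

To treat the remaining terms, freeze no point and write
\begin{equation}\label{pair}
E[L_N|X_1=x,Y_1=y]=EL_N+a(x)+a(y)+K^0(x,y).
\end{equation}
Their variance is $2N\|\Pi a\|_2^2+N^2\|\tilde K^0\|_{HS}^2$, and the second summand is
at most $C_MV_N$ by (\ref{norms}). By the triangle inequality, two coinciding points may
be matched to each other. So (\ref{pair}) differs from $EL_{N-1}$ by at most $|x-y|$,
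and $2\Pi a(x)+\tilde K^0(x,x)$ is constant up to $O(\ell)$. Since
$\int\tilde K^0(x,x)^2dx\le\nu\|\tilde K^0\|_{HS}^2$ and $\Pi a$ has mean zero, we get
$N\|\Pi a\|_2^2\le C_MV_N$. Thus $\Var F\le C_MV_N$, and (\ref{cells}) with $M=1$ gives
$\Var L_N\le CV_N$.

For later use, let $0<\eps<1/2$ and $n_0=\lfloor(1-\eps)N\rfloor$, and let $F^*$ be the
expectation of $F$ given the first $n_0$ points of each sample. As
$NE\|\varphi_0\|_2^2\le\Var F$, the bound (\ref{log}) holds for $E\|\varphi_n\|_2^2$
too. By symmetry $E(F-F^*)^2\le4\sum_{n\ge n_0}E\|\varphi_n\|_2^2$. Hence, for
$N\ge1/\eps$,
\begin{equation}\label{trunc}
E(L_N-F^*)^2\le\big(CM^{-2}+C_M\,\eps\log(1/\eps)\big)V_N .
\end{equation}

\medskip\noindent\emph{The lower bound on the variance.}
We need the following lemma, which is proved in Section 3.

\begin{lemma}\label{short}
For each $z\in Q$ there is a random variable $R_z\ge1$, with
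$P(R_z>t)\le Ce^{-ct^{1/4}}$, which has the following property. If $X_1$ is replaced by
any $x\in Q$ with $|x-z|\le\sqrt d\,\ell$, then for every $j$, the length of every
matching that pairs $x$ with $Y_j$ exceeds the minimum by at least
$\frac12|x-Y_j|-\ell R_z$.
\end{lemma}

Let $f\in L_0^2$ with $|f|\le1$, and let $E_\pm$ denote expectation when the $X_i$ have
density $1\pm f$. We claim that for every $\lambda$-Lipschitz function $u$ with
$\lambda\le1/4$,
\begin{equation}\label{lower}
\tfrac12(E_+L_N+E_-L_N)-EL_N\ge N\int uf-CN\ell\lambda(\lambda+\|f\|_\infty).
\end{equation}
Condition on $Y$. Let $\mu_\pm$ be the law of the row
$\big(|x-Y_j|\pm(u(Y_j)-u(x))\big)_j$ when $x$ has density $1\pm f$, and let $\mu$ be
the law of the unperturbed row. The terms in $u$ add the same amount to every
assignment, so
$$E\Psi(\mu_+)+E\Psi(\mu_-)=E_+L_N+E_-L_N-2N\int uf.$$
Let $c_j(x)$ be the least length of a matching that pairs $X_1=x$ with $Y_j$. It equals
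$|x-Y_j|$ plus a term independent of $x$. Let $i=i(x)$ minimize it, and define
$D_\pm(x)\ge0$ by
$$\min_j\big[c_j(x)\pm(u(Y_j)-u(x))\big]=c_i(x)\pm(u(Y_i)-u(x))-D_\pm(x).$$
Adding the inequalities (\ref{tangent}) for $\mu'=\mu_+$ and $\mu'=\mu_-$ gives
$$E\big[\Psi(\mu_+)+\Psi(\mu_-)-2\Psi(\mu)\big]\ge
2NE\int\big[f(x)(u(Y_i)-u(x))-D_+(x)-D_-(x)\big]dx.$$
The term in $f$ is at least $-2\lambda\|f\|_\infty EL_N$. So (\ref{lower}) will follow
from $E\int D_\pm\le C\lambda^2\ell$.

Suppose that $D_\pm(x)>0$ and $|x-z|\le\sqrt d\,\ell$, and put $b=6\ell R_z$. For some
$j\ne i$, both $D_\pm(x)$ and $c_j(x)-c_i(x)$ lie in $[0,\lambda|Y_i-Y_j|]$. Write
$\rho=|x-Y_i|$ and $\rho'=|x-Y_j|$. Lemma \ref{short} gives $\rho\le2\ell R_z$ and
$\rho'/2-\ell R_z\le(\rho+\rho')/4$, so $\rho,\rho'\le b$. After integration over the
angles, the volume element in the coordinates $\rho,\rho'$ is a constant times
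$h^{d-3}\rho\rho'|Y_i-Y_j|^{-1}d\rho\,d\rho'$, where $h\le b$ is the distance from $x$
to the line $Y_iY_j$. For given $i,j$, the difference $\rho'-\rho$ is confined to an
interval of length $\lambda|Y_i-Y_j|$. Since $d\ge3$, the corresponding $x$ fill a
volume at most $C\lambda b^d$. If $J$ is the number of points $Y_j$ within
$b+\sqrt d\,\ell$ of $z$, it follows that
$$E\int_{|x-z|\le\sqrt d\,\ell}D_\pm\le C\lambda^2\ell^{d+1}E[R_z^{d+1}J^2]
\le C\lambda^2\ell^{d+1}.$$
The last step uses the Cauchy--Schwarz inequality on each event $k\le R_z<k+1$.
Covering $Q$ by $CN$ such balls proves (\ref{lower}).

Now take $f=te_k$ and $u=\theta_kf$, where $\theta_k=c/(\ell|k|^2)$, $|k|\le c/\ell$
and $c$ is small. The right side of (\ref{lower}) is at least $Nt^2\theta_k/2$. Letting
$t\to0$, we get $(N-1)\langle e_k,K^{XX}e_k\rangle\ge\theta_k$ for the kernel with no
frozen point. Therefore
$$\Var L_N\ge\binom N2\|K^{XX}\|_{HS}^2\ge c\ell^{-2}\sum_{0<|k|\le c/\ell}|k|^{-4}
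\ge cV_N,$$
and (a) is proved.

\medskip\noindent\emph{Dimension three.}
Fix $k$ with $|k|=1$ and $t>0$. Take $f=tN^{-1/2}e_k$ and $u=\theta_kf$. This is allowed
for large $N$, since $\lambda=O(tN^{-1/6})$. The likelihood ratio
$\Gamma_N=\frac12\sum_\pm\prod_i(1\pm f(X_i))$ satisfies $E\Gamma_N=1$,
$E\Gamma_N^2\le e^{t^2}$ and $E\Gamma_N^4\le C_t$. By (\ref{lower}) and (a),
$E[Z_N\Gamma_N]\ge c_1t^2$, with $c_1>0$ independent of $t$.

Suppose that $Z_N\to Z$ in law along a subsequence. Along a further subsequence,
$(Z_N,\Gamma_N)\to(Z,\Gamma)$. By uniform integrability, $E\Gamma=1$,
$E\Gamma^2\le e^{t^2}$ and $E[Z\Gamma]\ge c_1t^2$. The Jensen and Cauchy--Schwarz
inequalities give
$$e^{t^2}\le E[\Gamma e^{Z/c_1}]\le e^{t^2/2}\big(Ee^{2Z/c_1}\big)^{1/2}.$$
As $t$ is arbitrary, (d) follows.

\medskip\noindent\emph{The central limit theorem.}
Let $d\ge4$. By (a) and (\ref{trunc}), it suffices to prove asymptotic normality of
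$F^*$ for $M$ large and then $\eps$ small, in which case $\Var F^*\asymp V_N$. In this
step constants may depend on $M$ and $\eps$. As in the second order Poincar\'e
inequalities of \cite{Ch}, normality comes from the small operator norm of the
second-order kernels.

Reveal the $2n_0$ points $U_1,\ldots,U_{2n_0}$ on which $F^*$ depends one at a time.
Then $F^*-EF^*=\sum_j\psi_j(U_j)$, where $\psi_j$ is the first-order kernel of $F$ for
$U_j$, with $U_1,\ldots,U_{j-1}$ frozen. These martingale increments are bounded by
$\sqrt d=o(\sqrt{V_N})$. By the martingale central limit theorem
\cite[Corollary 3.1]{HH}, it is enough to show that the sum
$\sum_j\|\psi_j\|_2^2$ of their conditional variances has standard deviation $o(V_N)$.

Up to exchanging $X$ and $Y$, each $\psi_j$ is a conditional expectation of some
$\varphi_n$ with $n<n_0$. Hence $E\|\psi_j\|_2^2\le CV_N/N$. For $i<j$ we have
$\psi_j=\bar\psi+\tilde K(\cdot,U_i)$, where $\bar\psi$ is the average of $\psi_j$ over
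$U_i$ and $\tilde K$ is a second-order kernel of $F$ with $m,m'\ge\eps N$. As $\tilde K$
is constant on products of cells, $\|\tilde K(\cdot,x)\|_2^2\le\nu\|\tilde K\|^2$ for
all $x$. So the variance of $\|\psi_j\|_2^2$ with respect to $U_i$ is at most
$$8\|\tilde K\|^2\|\bar\psi\|_2^2+2\int\|\tilde K(\cdot,x)\|_2^4\,dx
\le\|\tilde K\|^2\big(8\|\bar\psi\|_2^2+2\nu\|\tilde K\|_{HS}^2\big).$$
By (\ref{norms}) this has expectation at most $CV_N/(N^3\ell^2)$. The Efron--Stein
inequality gives $\Var\|\psi_j\|_2^2\le CV_N/(N\ell)^2$. Therefore
$\sum_j\|\psi_j\|_2^2$ has standard deviation at most $C\sqrt{V_N}/\ell$. This is
$o(V_N)$ because $\ell^2V_N\to\infty$ for $d\ge4$, and (b) is proved.

\medskip\noindent\emph{Convergence of the variance.}
Let $d\ge5$. Let $\varphi=\varphi_{n,n'}$ be the first-order kernel of $L_N$ for a free
$X_i$, when $X_1,\ldots,X_n$ and $Y_1,\ldots,Y_{n'}$ are frozen. The expectation of
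$L_N$ given the first $n_0$ points of each sample is at least as close to $L_N$ in $L^2$
as $F^*$ is. By symmetry its variance is
$\sum_{n<n_0}E(\|\varphi_{n,0}\|_2^2+\|\varphi_{n,n_0}\|_2^2)$. In view of
(\ref{trunc}), it suffices to show that whenever $(n/N,n'/N)\to(t,t')\in[0,1)^2$, the
quantity $\ell^{-2}E\|\varphi\|_2^2$ tends to a finite limit depending only on $(t,t')$.
Such convergence is automatically locally uniform, with a continuous limit. Constants may
now depend on $t,t'$.

Fix integers $R$ and $S$, with $R$ dividing $S$. Divide $Q$ into
$\lfloor1/(S\ell)\rfloor^d$ equal cubes, called blocks, and each block into $(S/R)^d$
equal cubes, called boxes. Let $\Pi$ now denote averaging over boxes. Since
$E\varphi=a$,
\begin{equation}\label{three}
E\|\varphi\|_2^2=E\|\varphi-\Pi\varphi\|_2^2+\|\Pi a\|_2^2+E\|\Pi(\varphi-a)\|_2^2 .
\end{equation}
The function $\varphi-a$ is a sum of at most $2N$ martingale increments of the form
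$K(\cdot,U_i)$. By (\ref{norms}), the last term of (\ref{three}) is at most
$C\ell^2R^{4-d}$.

For the middle term, put $n''=\lfloor N/2\rfloor$ and $\varphi'=\varphi_{0,n''}$. Let
$\gamma$ be the function equal on each box $B$ to
$$\frac1{n''|B|}\,E\sum_{j\le n''}1_B(Y_j)\,(\varphi'-\Pi\varphi')(Y_j).$$
Since $E[\varphi'(x)|Y_1=y]=a(x)+K^0(x,y)$, this is the mean of $K^0(y,y)$ over $B$
minus the mean of $K^0$ over $B\times B$. Moreover $2a(y)+K^0(y,y)$ is constant, by
(\ref{pair}). Thus $2\Pi a(y)+\gamma(y)+(\Pi K^0\Pi)(y,y)$ is constant. By
(\ref{norms}) the last function has squared norm at most
$CNR^{-d}\|\Pi K^0\|_{HS}^2\le C\ell^2R^{-d}$. Hence
\begin{equation}\label{mid}
\|\Pi a\|_2=\tfrac12\big\|\gamma-\textstyle\int\gamma\big\|_2+O(\ell R^{-d/2}).
\end{equation}

It remains to approximate $\varphi-\Pi\varphi$, and likewise $\varphi'-\Pi\varphi'$, by
local functions. In each block take the shortest matching of maximal cardinality, which
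is almost surely unique, and complete it by the dyadic procedure of
\cite[Section 2]{BM}. The completion involves on average at most $CNS^{-d/2}$ points and
a length at most $CN\ell S^{1-d/2}$. Indeed, that estimate only uses that the mean
absolute difference between the two counts in a set $B$ is at most $\sqrt{2N|B|}$. The
mean length inside the blocks is given asymptotically by the Poisson version of the
theorem of \cite{BM}. So there are $\eta_S$, tending to $0$ as $S\to\infty$, such that
for large $N$ our matching has mean length at most $EL_N+\eta_SN\ell$, and on average at
most $\eta_SN$ points are matched outside their block.

Given the frozen points and a free $X_i$ at $x$, let $g(x)$ be the expectation of the
unit vector pointing to $x$ from its partner in the block, counted as $0$ if there is
none. Let $w$ be a vector field depending on the frozen points. Assume that on each box
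it is smooth and tangent to the faces, with $|w|\le1$ and $|\nabla w|\le1/\ell$. Move
each free $X_i$ by $s\ell w(X_i)$, where $s=\eta_S^{1/2}$. By (\ref{tangent}) and a
change of variables, the mean minimum length increases by at least
$$mE\int[\varphi(x+s\ell w(x))-\varphi(x)]\,dx
=m\ell\Big(sE\int w\cdot\nabla\varphi+O(s^2)\Big).$$
By (\ref{semi}), applied to the block matching, it increases by at most
$m\ell sE\int w\cdot g+CN\ell s^2$. Hence
\begin{equation}\label{weak}
E\int w\cdot(\nabla\varphi-g)\le C\eta_S^{1/2}.
\end{equation}

On each box, the $k$th cosine coefficient of $\varphi-\Pi\varphi$ is a fixed multiple of
the integral of $\nabla\varphi$ against the gradient of the $k$th cosine of that box.
Take $w$ proportional to this gradient, with a sign chosen separately in each box as a
function of the frozen points. Then (\ref{weak}) shows that replacing $\nabla\varphi$ by
$g$ changes the $k$th coefficient of $(\varphi-\Pi\varphi)/\ell$ by at most
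$C_{R,k}\eta_S^{1/2}$, in expectation and on average over the boxes. Both coefficients
are bounded by $C_{R,k}$. Also, Fej\'er means converge uniformly on the class of
$1$-Lipschitz functions. Choosing first their order and then $S$, we thus approximate
$(\varphi-\Pi\varphi)/\ell$ by a bounded cosine sum whose coefficients are integrals of
$g$. The supremum of the error over a box is as small as we wish, in mean square and on
average over the boxes.

After rescaling, $g$ is in every block the same function of the frozen points of that
block. As $N\to\infty$, the frozen and free points of a rescaled block converge in total
variation to independent Poisson processes. So, when computed with the approximating
sums, $\ell^{-2}E\|\varphi-\Pi\varphi\|_2^2$ and $\ell^{-1}\|\gamma-\int\gamma\|_2$
converge, to limits that depend on the sequence $(n,n')$ only through $(t,t')$. Taking
$R$ large in (\ref{three}) and (\ref{mid}), we see that
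$\ell^{-1}(E\|\varphi\|_2^2)^{1/2}$ is eventually within any prescribed distance of such
a convergent sequence. This proves (c), and Theorem \ref{th1} is established, subject to
Lemma \ref{short}.

\section{Proof of Lemma \ref{short} and Theorem \ref{th2}.}

Dilate $Q$ to the cube of side $\Lambda=N^{1/d}$, and let
$\xi=\sum\delta_{X_i}-\sum\delta_{Y_i}$. By Kantorovich duality, the minimum length is
the maximum of $\int\phi\,d\xi$ over $1$-Lipschitz $\phi$. A maximizer has slope $1$
along every optimal edge. We shall show that at large distances its slope is at most
$1/2$. As in the large-scale regularity theory of stochastic homogenization \cite{AS},
we do so by comparing $\phi$ with the minimizers of a deterministic functional.

To define that functional, let $\xi$ be for the moment the difference of two independent
Poisson processes of intensity $1$ on $\R^d$. For $|q|\le1$, a \emph{corrector} of slope
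$q$ and amplitude $a$ is a measurable, translation covariant field
$\chi(x)=\chi(x,\xi)$ such that $|\chi|\le a$ and $q\cdot x+\chi(x)$ is $1$-Lipschitz.
Put
$$\val\chi=E\int_{[0,1]^d}\chi\,d\xi,\qquad\Phi_a(q)=-\sup_\chi\val\chi,\qquad
\Phi=\inf_a\Phi_a ,$$
where the supremum is over these correctors. The functions $\Phi_a$ and $\Phi$ are
nonpositive, convex and radial.

\begin{lemma}\label{Phi}
The functions $\Phi_a$ and $\Phi$ vanish for $|q|=1$ and are uniformly H\"older
continuous with exponent $1/d$. There is $c_0>0$ such that $\Phi(q)-c_0|q|^2$ is convex.
\end{lemma}

\begin{proof}
A corrector has $E\nabla\chi=0$, so $E|\nabla\chi|^2\le1-|q|^2$. Let the subscript $t$
denote convolution with a smooth even probability density supported in the ball of
radius $t$. Then $\val(\chi-\chi_t)\le Ct$. The spectral measure of $\xi$ is a multiple
of Lebesgue measure, and $|k|^{-2}$ is locally integrable for $d\ge3$. So the
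Cauchy--Schwarz inequality in the spectral representation gives
$$\val\chi_t=E[\chi(0)\xi_t(0)]\le Ct^{1-d/2}(E|\nabla\chi|^2)^{1/2}.$$
Optimizing in $t$ gives $-C(1-|q|)^{1/d}\le\Phi\le\Phi_a\le0$. The H\"older bound
follows, because the increments of a convex nondecreasing function on $[0,1]$ are
largest at $1$.

Let $\chi^\pm$ be correctors of slopes $q\pm h$. Let $\xi^\pm$ be $\xi$ with its
positive points translated by $\pm v$; it has the law of $\xi$. Put
$\psi^\pm(x)=(q\pm h)\cdot x+\chi^\pm(x,\xi^\pm)$, $b=(\psi^++\psi^-)/2$ and
$$\psi(x)=\min\Big\{b(x)+|v|,\ \inf_y\big(b(y)+|x-y|\big)\Big\},$$
where $y$ runs over the negative points. Then $\psi-q\cdot x$ is a corrector of slope
$q$, and $\psi(y)=b(y)$. If $W(x)$ is the inverse of the distance from $x$ to the
negative points, (\ref{semi}) gives
$$\psi(x)\ge\tfrac12\big(\psi^+(x+v)+\psi^-(x-v)\big)-\tfrac12|v|^2W(x).$$
Hence this corrector has value at least
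$\frac12(\val\chi^++\val\chi^-)+h\cdot v-C|v|^2$. Optimizing in $v$ gives
$\Phi(q)\le\frac12(\Phi(q+h)+\Phi(q-h))-c_0|h|^2$.
\end{proof}

Let $B$ be a cube of side $r\ge1$ and center $z_B$, and let $(\nabla\psi)_B$ denote the
mean of $\nabla\psi$ over $B$. Given constants $C_0,\delta>0$, we call $B$ \emph{good}
if:
\begin{itemize}
\item[(i)] $|\xi(B)|\le C_0r^{d-5/4}$;
\item[(ii)] every $1$-Lipschitz $\psi$ satisfies
$r^{-d}\int_B(\psi-\psi(z_B))\,d\xi\le-\Phi((\nabla\psi)_B)+C_0r^{-\delta}$;
\item[(iii)] for every $|q|\le1$ there is a Lipschitz function $\chi$, vanishing on
$\partial B$, with $|q+\nabla\chi|\le1+C_0r^{-\delta}$ and
$r^{-d}\int_B\chi\,d\xi\ge-\Phi(q)-C_0r^{-\delta}$.
\end{itemize}

\begin{lemma}\label{good}
For suitable $C_0$ and $\delta$, the cube $B$ is good with probability at least
$1-Ce^{-c\sqrt r}$.
\end{lemma}

\begin{proof}
Suppose that a function $H$ of $\xi|_B$ changes by at most $Cr$ when a point is added.
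Azuma's inequality given the number of points, together with the Poisson tail bound,
yields
\begin{equation}\label{conc}
P(|H-EH|>r^{d-1/4})\le Ce^{-cr^{d-5/2}}\le Ce^{-c\sqrt r}.
\end{equation}
The choice $H=r\xi(B)$ gives (i).

Let $a=r^{1-1/(4d)}$. By the classical entropy bound for Lipschitz functions, those that
are $1$-Lipschitz on $B$ and vanish at $z_B$ have an $a$-net, for the uniform norm, of
cardinality at most $\exp(C(r/a)^d)=\exp(Cr^{1/4})$. For $w$ in the net, let $H_w$ be
the maximum of $\int_B\psi\,d\xi$ over $1$-Lipschitz $\psi$ with $|\psi-w|\le a$. Let
$\psi_z$ be a measurably chosen maximizer for $\xi$ translated by $-z$, and set
$$\chi(x)=r^{-d}\int_{x-B}(\psi_z-w)(x-z)\,dz .$$
This field is covariant, $|\chi|\le a$, and $\val\chi=r^{-d}EH_w$. Its gradient is an
average of the $\nabla\psi_z$, minus $(\nabla w)_B$, plus a boundary term of size at
most $Ca/r$. Dividing $\chi$ by $1+Ca/r$ therefore gives a corrector, and by Lemma
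\ref{Phi}
$$r^{-d}EH_w\le-\Phi_a((\nabla w)_B)+C(a/r)^{1/d}.$$
If $|\psi-w|\le a$, then $|(\nabla\psi)_B-(\nabla w)_B|\le Ca/r$. So (\ref{conc}) and a
union bound over the net prove (ii), even with $\Phi_a$ in place of $\Phi$.

Apply this stronger form to $\psi=q\cdot x+\chi$, where $\chi$ is a corrector of slope
$q$ and amplitude $2a$, and take expectations. The exceptional event and the term
$\chi(z_B)\xi(B)$ contribute $O(r^{-\delta})$, so $\Phi_a-\Phi_{2a}\le Cr^{-\delta}$.
Summing over $a,2a,4a,\ldots$ gives $\Phi_a-\Phi\le Cr^{-\delta}$.

Now take a corrector of slope $q$ and amplitude $a$ with value at least
$-\Phi(q)-Cr^{-\delta}$, and multiply it by $\min\{1,\dist(x,\partial B)/\sqrt{ar}\}$.
This shows that the maximum of $r^{-d}\int_B\chi\,d\xi$, over all $\chi$ vanishing on
$\partial B$ with $|q+\nabla\chi|\le1+\sqrt{a/r}$, has mean at least
$-\Phi(q)-Cr^{-\delta}$. Applying (\ref{conc}) for all $q$ in a $1/r$-net proves (iii).
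\end{proof}

We return to the sample of size $N$. Extend $\xi$ and an optimal $\phi$ to $\R^d$ by
successive even reflections in the faces of $[0,\Lambda]^d$. Then $\phi$ is bounded and
$1$-Lipschitz, and has slope $1$ along the edges of the reflected matching. Summing over
these edges, we get
\begin{equation}\label{locopt}
\int(\psi-\phi)\,d\xi\le0\quad
\mbox{for every $1$-Lipschitz $\psi$ equal to $\phi$ off a bounded set.}
\end{equation}
A \emph{grid cube} is a cube of the lattice $r\mathbf Z^d$, where $r=2^{-k}\Lambda$ and
$k\ge1$. On such a cube the law of $\xi$ has a density at most $C$ with respect to the
Poisson law. Indeed, each sample is a Poisson process conditioned to have $N$ points,
and the cube has volume at most $N/8$. Hence Lemma \ref{good} holds for grid cubes.

If the $2^d$ grid cubes of side $\Lambda/2$ in $[0,\Lambda]^d$ are good, then (i) and
(ii), with $\Phi\ge\Phi(0)$, bound the minimum length above by
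$N(-\Phi(0)+C\Lambda^{-c})$. Property (iii) with $q=0$ bounds it below by
$N(-\Phi(0)-C\Lambda^{-c})$. Thus $\beta(d)=-\Phi(0)$, and the second bound of Theorem
\ref{th2} follows.

By a \emph{minimizer} in a cube $U$ we mean a $1$-Lipschitz function $w$ that minimizes
$$\mathcal E(w)=|U|^{-1}\int_U\Phi(\nabla w)$$
among the $1$-Lipschitz functions with the same boundary values.

\begin{lemma}\label{approx}
There is $\delta'>0$ with the following property. Let $\rho$ be large and
$\rho^{0.9}/2<r\le\rho^{0.9}$. Let $U$ be a cube of side between $4\rho$ and $6\rho$
which is a union of good grid cubes of side $r$. Then there is a minimizer $w$ in $U$
with $|\phi-w|\le C\rho^{1-\delta'}$.
\end{lemma}

\begin{proof}
Let $s=\rho^{0.95}$. Let $\eps$ be a negative power of $\rho$, with exponent so close to
$0$ that $\eps$ dominates the errors below. For $\psi$ which is $1$-Lipschitz on $U$,
let $\psi_s$ be the mollification at scale $s$ of a $1$-Lipschitz extension, and put
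$$I(\psi)=|U|^{-1}\sum_{B\subset U}\int_B(\psi-\psi(z_B))\,d\xi .$$
Up to $O(r/s)$, the field $\nabla\psi_s$ is the mollification of the piecewise constant
field $(\nabla\psi)_B$. So (ii), Jensen's inequality and Lemma \ref{Phi} give
\begin{equation}\label{up}
I(\psi)\le-\mathcal E(\psi_s)+\eps .
\end{equation}

Let $w$ minimize $\mathcal E$ among the $1$-Lipschitz functions with
$|w-\phi|\le\sqrt\eps\rho$ on $\partial U$. It is a minimizer in $U$. On each $B$, the
function $w_s$ is the sum of an affine function and a $Cr/s$-Lipschitz one. Applying
(ii) to positive and negative multiples of each, and recalling that $\Phi=0$ on the unit
sphere, we get $|I(w_s)|\le C(r^{-\delta}+r/s)$. Add to $w_s$, on each $B$, the function
given by (iii) for $q=\nabla w_s(z_B)$. Then divide by $1+C(r^{-\delta}+r/s)$ and adjust
the additive constant. Using (i) and Jensen's inequality, we obtain a $1$-Lipschitz
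function $\psi^0$ with
\begin{equation}\label{down}
|\psi^0-w|\le\eps\rho,\qquad I(\psi^0)\ge-\mathcal E(w)-\eps .
\end{equation}

Let $b=(\sqrt\eps+\eps)\rho$ and $\psi^1=\med(\phi-b,\psi^0,\phi+b)$, where $\med$ is
the median. Both $\psi^1$ and $\phi+\psi^0-\psi^1=\med(\psi^0-b,\phi,\psi^0+b)$ are
$1$-Lipschitz, and the latter equals $\phi$ on $\partial U$. By (\ref{locopt}),
$\int_U(\psi^0-\psi^1)\,d\xi\le0$. Since $|\psi^0-\psi^1|\le C\rho$, property (i) gives
$I(\psi^0)\le I(\psi^1)+C\rho r^{-5/4}\le I(\psi^1)+\eps$. With (\ref{up}) and
(\ref{down}), this yields $\mathcal E(\psi^1_s)\le\mathcal E(w)+3\eps$.

The function $w'=\phi+(\psi^1_s-\phi)/(1+2\sqrt\eps)$ is $1$-Lipschitz and lies within
$\sqrt\eps\rho$ of $\phi$ on all of $U$. By convexity,
$\mathcal E(w')\le\mathcal E(w)+C\sqrt\eps$. As $(w+w')/2$ competes with $w$, uniform
convexity gives $\int_U|\nabla(w-w')|^2\le C\sqrt\eps|U|$. The gradients are bounded, so
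Morrey's inequality with exponent $2d$ bounds the oscillation of $w-w'$ by
$C\rho\eps^{1/(4d)}$. Finally $|w-w'|\le2\sqrt\eps\rho$ on $\partial U$, and the lemma
follows.
\end{proof}

We have no upper bound on the second derivatives of $\Phi$, so standard regularity
theory does not apply to minimizers. However, it is enough that $\Phi$ be twice
differentiable on one sphere. Write $\Phi(q)=h(|q|)$, and fix $p\in(1/4,1/3)$ at which
the monotone function $h'$ is differentiable. The next lemma uses the two-point method
of Ishii and Lions \cite{IL}.

\begin{lemma}\label{twopoint}
For $0<\gamma<1$ there are $\eta,\tau_0>0$ with the following property. Let
$0<\tau\le\tau_0$ and $\omega(t)=pt+\tau t^{1-\gamma}$. Let $|x_0-y_0|=1$, and let $w$
be a minimizer in a cube of side at most $6$ containing the closed balls of radius $1/4$
about $x_0$ and $y_0$. Then, somewhere in the product of these balls, the function
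$w(x)-w(y)-\omega(|x-y|)$ exceeds its value at $(x_0,y_0)$ by more than $\eta\tau$.
\end{lemma}

\begin{proof}
On $J=(p-4\tau,p+4\tau)$, replace the measure $h''$ by the constant density $h''(p)$.
Let $\tilde h$ be the resulting function that equals $h$ to the left of $J$, and put
$\tilde\Phi(q)=\tilde h(|q|)$. Then $\tilde\Phi-c_0|q|^2$ is convex, and
$\tilde\Phi-\Phi$ is $\kappa$-Lipschitz with $\kappa=o(\tau)$ as $\tau\to0$. In the
shell $|q|\in J$, the matrix $D^2\tilde\Phi$ and its derivatives are bounded uniformly
in $\tau$.

Let $\tilde w$ be the minimizer for $\tilde\Phi$ with the boundary values of $w$. Put
$u=w-\tilde w$ and $A_t=\{u>t\}$ for $t\ge0$. Compare $w$ with $w-(u-t)_+/2$, and
$\tilde w$ with $\tilde w+(u-t)_+/2$. Adding the two inequalities gives
$c_0\int_{A_t}|\nabla u|^2\le\kappa\int_{A_t}|\nabla u|$, whence
$\int_{A_t}|\nabla u|\le C\kappa|A_t|$. By Sobolev's inequality, $m(t)=\int(u-t)_+$
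satisfies $m\le C\kappa|A_t|^{1+1/d}=C\kappa(-m')^{1+1/d}$. So $m$ vanishes for
$t\ge C\kappa$. The same applies to $-u$, and therefore $|w-\tilde w|\le C\kappa$.

Suppose that a smooth function $P$ touches $\tilde w$ from above at an interior point
where $|\nabla P|\in J$. Then at that point
\begin{equation}\label{visc}
\tr\big(D^2\tilde\Phi(\nabla P)\,D^2P\big)\ge0 .
\end{equation}
Otherwise we may assume that the contact is strict and that
$\dv\nabla\tilde\Phi(\nabla P)<0$ nearby. Replace $\tilde w$ near the point by
$\min(\tilde w,P-t)$, with $t>0$ small. By convexity this lowers
$\int\tilde\Phi(\nabla\tilde w)$ by at least
$-\int(\tilde w-P+t)_+\dv\nabla\tilde\Phi(\nabla P)>0$, which is impossible. The reverse
of (\ref{visc}) holds for contact from below.

Assume now that the conclusion fails, with $\eta\le1/32$ and $\tau$ so small that
$|w-\tilde w|\le\eta\tau/4$. Put $\sigma=64\eta\tau$. Then
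$$\tilde w(x)-\tilde w(y)-\omega(|x-y|)-\sigma|x-x_0|^2-\sigma|y-y_0|^2$$
attains its maximum over the product of the balls at an interior point $(x,y)$. Let
$t=|x-y|\in[1/2,3/2]$, $e=(x-y)/t$ and $q=\omega'(t)e$, and let $H$ be the Hessian of
$\omega(|x-y|)$ there. The theorem on sums \cite[Theorem 3.2]{CIL} provides symmetric
matrices $S,S'$ with
$$-(1+\|H\|)I\le\begin{pmatrix}S&0\\0&-S'\end{pmatrix}\le H+H^2,$$
such that $(q+2\sigma(x-x_0),S+2\sigma I)$ is a limit of second-order superjets of
$\tilde w$, and $(q-2\sigma(y-y_0),S'-2\sigma I)$ is a limit of subjets. In particular
$S$ and $S'$ are bounded. Testing on vectors $(\zeta,\zeta)$ gives $S\le S'$. Testing on
$(e,-e)$ gives, for small $\tau$,
$$e\cdot(S'-S)e\ge-4\omega''(t)-8\omega''(t)^2\ge c_\gamma\tau .$$
Hence $\tr(D^2\tilde\Phi(q)(S'-S))\ge2c_0c_\gamma\tau$. On the other hand
$p\le|q|\le p+2\tau$, and both gradients are within $\sigma/2\le\tau$ of $q$. So
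(\ref{visc}) and its reverse give $\tr(D^2\tilde\Phi(q)(S'-S))\le C\sigma=64C\eta\tau$.
For small $\eta$ this is a contradiction.
\end{proof}

We can now prove Lemma \ref{short}. Fix $z$, and let $R\ge1$ be the least number such
that every grid cube of side $r>R$ within distance $r^2$ of $z$ is good. By Lemma
\ref{good}, $P(R>t)\le Ce^{-c\sqrt t}$. Move $X_1$ to an arbitrary point. By continuity
we may assume that it lies on the boundary of no grid cube. Good cubes remain good after
a fixed increase of $C_0$. Let $\phi$ be optimal for the new configuration, fix
$0<\gamma<\min(\delta',1/4)$, and let $(x_0,y_0)$ maximize
$$\Theta(x,y)=\phi(x)-\phi(y)-p|x-y|-|x-y|^{1-\gamma}-|x-z|^{3/4}$$
over $\R^d\times\R^d$. Put $\rho=|x_0-y_0|$. Since $\Theta(x_0,y_0)\ge\Theta(z,z)=0$, we
have $\rho\le C\Lambda$ and $|x_0-z|\le\rho^{4/3}$.

Suppose that $\rho\ge C_1R^2$, with $C_1$ large. There is a grid size
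$r\in(\rho^{0.9}/2,\rho^{0.9}]$, and $r>R$. All grid cubes of side $r$ within distance
$C\rho$ of $x_0$ are within $r^2$ of $z$, hence good. Lemma \ref{approx} gives a
minimizer $w$, with $|\phi-w|\le C\rho^{1-\delta'}$, in a cube containing the ball of
radius $2\rho$ about $x_0$. Divide all lengths by $\rho$ and put $\tau=\rho^{-\gamma}$.
By the maximality of $(x_0,y_0)$, the function in Lemma \ref{twopoint} exceeds its value
at that point by at most $C\rho^{-\delta'}+\rho^{-1/4}$. This is less than $\eta\tau$, a
contradiction.

Thus $\Theta\le\rho\le C_1R^2$ everywhere. Since $p<1/3$, we conclude that
$$\phi(x)-\phi(y)\le\tfrac12|x-y|+CR^2\qquad\mbox{for $|x-z|\le\sqrt d$ and all $y$.}$$
The excess of a matching over the minimum is the sum, over its edges $(x,y)$, of the
nonnegative terms $|x-y|-\phi(x)+\phi(y)$. Lemma \ref{short} follows, with $R_z=CR^2$.

Finally, return to the unit cube. Apply Lemma \ref{short} with $x$ an independent copy
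of $X_1$, and with $z$ the nearest point to $x$ in $Q\cap\ell\mathbf Z^d$. The optimal
edge at $x$ has length at most $2\ell R_z$. This gives the first bound of Theorem
\ref{th2}, and both theorems are proved.

\section{Concluding remarks.}

\noindent 1) We have not identified the limit law for $d=3$, nor shown that
$\Var L_N/V_N$ converges for $d=3,4$. By analogy with \cite{FM}, we expect that for
$d=3$ the variable $Z_N$ converges to a positive multiple of
$\sum_{k\in\mathbf N^3\setminus\{0\}}|k|^{-2}(g_k^2-1)$, with independent standard
Gaussian $g_k$. Lemma \ref{green} and (\ref{lower}) compare the second Hoeffding kernel
with the Green operator only up to constants, and we do not show that the higher kernels
are negligible.

\noindent 2) The centering in Theorem \ref{th1} is $EL_N$. The exponent $c$ in Theorem
\ref{th2} is small, and it does not allow one to replace $EL_N$ by $\beta(d)N^{1-1/d}$.

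\noindent 3) Lemma \ref{convex} involves no geometry. It applies to every cost function,
and to any random assignment problem with independent, identically distributed rows.

\end{document}
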